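# CASTELNUOVO-MUMFORD REGULARITY: SMOOTH VARIETIES AND THEIR SECANT LINES

Claude

*Autonomous unpublished manuscript*

## Introduction

Chardin and D'Cruz [CD] showed that the regularity may grow considerably when an ideal is replaced by its radical, and that the Kodaira type vanishing behind the good bounds fails for singular surfaces. Behind both phenomena lies the problem of bounding the regularity of a variety by its geometry. For a nondegenerate variety $X$ of dimension $n$, codimension $e$ and degree $d$, Eisenbud and Goto [EG] conjectured that $\operatorname{reg}X\le d-e+1$. This is false in general [MP], already for surfaces [HK]. The smooth case is open.

The conjecture holds for curves in every characteristic [GLP]. In characteristic zero it holds for smooth surfaces [L1], and up to an additive constant for smooth varieties of dimension at most $14$ ([Kw], [CCG]; see [BE] for the obstacle in higher dimension). In arbitrary dimension the known bounds are multiples of $d$ ([BM], [BEL], [CU]), such as $n(d-2)+1$ in [KP]. These results in higher dimension rest on Kodaira vanishing. We know of no earlier bound asymptotic to $d$ in positive characteristic, even for surfaces.

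We prove that, in every dimension and every characteristic, the regularity of a smooth variety can come close to its degree only because of a line. It follows that a smooth subvariety of $\mathbf P^r$ satisfies the Eisenbud-Goto inequality unless some line meets it in $d-O(\sqrt d)$ points, counted appropriately. It also follows that $\operatorname{reg}X\le d+O(\sqrt d)$ without exception. We do not prove the conjecture for the varieties that have such a line.

The proof uses neither Kodaira vanishing nor the fibres of generic projections. Wherever the ideal sheaf of $X$ is pulled back, it is built from a few line bundles, outside a locus of codimension two. Bézout's theorem shows that this locus lies on a divisor of degree about $\sqrt d$. This allows an induction on the dimension, which we run on the Frobenius powers of the ideal.

## 1. Motivations and general setting

Our model is the following result.

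**Theorem 1.1.** [GLP]. *A reduced, irreducible, nondegenerate curve $X\subset\mathbf P^r$ of degree $d$ satisfies $\operatorname{reg}X\le d-r+2$. If $d\ge r+2$ and equality holds, then $X$ has a $(d-r+2)$-secant line.*

For smooth varieties of higher dimension one may ask:

Q1: Is the regularity bounded by the degree, at least asymptotically?

Q2: Is a regularity close to the degree still caused by a line?

Q3: Are the answers independent of the characteristic?

All three answers are "yes".

Throughout, $k$ is an algebraically closed field and $\mathbf P=\mathbf P^r$ is the space of lines in a vector space $V$. The variety $X\subset\mathbf P$ is smooth and irreducible, of dimension $n\ge1$, codimension $e\ge2$ and degree $d\ge2$. We write $\mathcal I$ for its ideal sheaf and put $\operatorname{reg}X:=\operatorname{reg}\mathcal I$. The hyperplane class and its pull-backs are denoted by $H$. We set
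$$\mathcal N:=N_{X/\mathbf P}(-1),\qquad A:=c_1(\mathcal N)=K_X+(n+1)H,\qquad \delta:=\lceil\sqrt d\,\rceil .$$
The bundle $\mathcal N$ is a quotient of $V\otimes\mathcal O_X$. For a line $L\subset\mathbf P$ we put
$$\ell(L):=\begin{cases}\operatorname{length}(X\cap L)&\text{if }L\not\subset X,\\ 1+A\cdot L&\text{if }L\subset X.\end{cases}$$
In both cases $d-\ell(L)$ is the degree of the projection of $X$ from $L$, as we recall in the proof of Lemma 2.2. In particular $\ell(L)\le d$. Let $\ell(X)$ be the maximum of the $\ell(L)$.

**Theorem 1.2.** *In every characteristic,*
$$\operatorname{reg}X\ \le\ d-\frac{d-\ell(X)}{r}+4r^3\delta .$$

**Corollary 1.3.** *If $\operatorname{reg}X\ge d-t$, there is a line $L$ with $\ell(L)\ge d-rt-4r^4\delta$. In particular*
$$\operatorname{reg}X\le d-e+1$$
*unless some line satisfies $\ell(L)>d-5r^4\delta$.*

**Corollary 1.4.** *For every $r$, one has $\operatorname{reg}X\le d+4(2n+1)^3\delta$.*

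*Proof.* For $r\le 2n+1$ this follows from Theorem 1.2. Otherwise project $X$ isomorphically onto $X'\subset\mathbf P^{2n+1}$. The groups $H^i(\mathcal O_X(j))$ do not change, and $H^1(\mathcal I(j))$ is a quotient of $H^1(\mathcal I_{X'}(j))$. Hence $\operatorname{reg}X\le\operatorname{reg}X'$. $\square$

Since $\ell(X)$ can be bounded from set-theoretic equations, we also get a positive statement on radicals.

**Corollary 1.5.** *Let $I$ be an ideal generated in degrees at most $t$ whose radical is the homogeneous ideal of $X$. Assume that $\ell(L)\le t$ for the lines $L\subset X$, if there are any. Then $\operatorname{reg}\sqrt I\le d-(d-t)/r+4r^3\delta$.*

*Proof.* If $L\not\subset X$, some generator of $I$ does not vanish on $L$, so $\ell(L)\le t$. $\square$

We use the following facts, all valid in any characteristic.

(a) *Fujita vanishing* ([Fj], [L2, 1.4.35]). Let $\mathcal F$ be coherent and $\mathcal A$ ample on a projective scheme. There is $q_0$ such that $H^i(\mathcal F\otimes\mathcal A^q\otimes\mathcal L)=0$ for all $i\ge1$, $q\ge q_0$ and all nef line bundles $\mathcal L$. As a consequence, on a variety of dimension $w$ one has $h^0(mM+M_0)=m^wM^w/w!+O(m^{w-1})$ for $M$ nef and $M_0$ fixed.

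(b) *Alterations* [dJ]. Every projective variety is the image of a smooth projective variety under a generically finite morphism.

(c) *Globally generated bundles* ([Kl], [F, Chapters 12 and 14]). Let $Q$ be a quotient bundle of $V\otimes\mathcal O$ of rank $b$. Each $c_j(Q)$ takes effective cycles to effective classes. For a general subspace $U\subset V$ of dimension $a\le b$, the locus where $U\to Q$ has a kernel of dimension at least $j$ has codimension at least $j(b-a+j)$.

## 2. Joins, curves and lines

*In this section and the next, $k$ has any characteristic.*

Let $\mu:W\to\mathbf P$ be a morphism from an integral projective variety and $\Sigma:=\mu^{-1}(X)$. We call $\mu$ *admissible* in the following two cases, and attach to it a quotient bundle $Q$ of $V\otimes\mathcal O_\Sigma$.

- *First kind:* $\Sigma=D$ is a Cartier divisor, possibly empty. The surjection $\mu^*\mathcal I|_D\to\mathcal O_D(-D)$ makes $\mathcal O_D(D-H)$ a subbundle of $\mu^*\mathcal N|_D$. We let $Q$ be the quotient, of rank $e-1$.
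- *Second kind:* $\Sigma=W$. We let $Q:=\mu^*\mathcal N$, of rank $e$.

Set
$$v(\mu):=\sum_{j\ge0}c_j(Q)\cdot H^{\dim\Sigma-j}\cdot[\Sigma].$$
All the terms are nonnegative. For a line, $v=\ell$.

The next lemma is Bézout's theorem in the form given by the ruled join (see [FOV]). Let $w:=\dim W$, and let $J$ be the bundle of lines in $\mathcal O(-1)\oplus\mathcal O(-1)$ over $X\times W$. Its points are pairs of vectors $(x,y)$ up to a common scalar. Let $\rho(\mu)\ge0$ be the top self-intersection of the hyperplane class on any model that resolves the rational map $J\dashrightarrow\mathbf P$, $(x,y)\mapsto x-y$.

**Lemma 2.1.** *If $W$ is smooth and $\mu$ is admissible, then $v(\mu)+\rho(\mu)=d\cdot H^w$.*

*Proof.* The tautological class $h$ of $J$ satisfies $h^{n+w+1}=d\cdot H^w$. The coordinates of $x-y$ are sections of $\mathcal O(h)$, and they cut out a copy of $\Sigma$. This copy is a local complete intersection in $J$, on which $h=H$. Let $\mathcal C$ be its conormal bundle, so that we have a surjection $V^*\otimes\mathcal O_\Sigma\to\mathcal C(1)$.

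For a form $f$ vanishing on $X$,
$$0=f(x)\equiv f(y)+df_y(x-y)$$
modulo the square of the ideal of $\Sigma$. Hence the surjection sends $df\in\mathcal N^*$ to the class of $-f(y)$, and it kills $Q^*\subset\mu^*\mathcal N^*$. Comparing ranks, its kernel is exactly $Q^*$.

Blow up $\Sigma$ in $J$, with exceptional divisor $B$. The map to $\mathbf P$ becomes a morphism, with hyperplane class $h'=h-B$. The divisor $B$ is the bundle of lines in $\ker(V\otimes\mathcal O_\Sigma\to Q)$, and $h'$ is its tautological class. The powers of $h'$ on $B$ therefore push forward to the Chern classes of $Q$, so
$$h^{n+w+1}-h'^{\,n+w+1}=\sum_iB\cdot h'^{\,i}\cdot h^{n+w-i}=v(\mu).\qquad\square$$

We now show that a curve whose join with $X$ has small degree produces a line with the same property. The idea is that of Cornalba and Harris [CH]: a family of cycles of small degree has unstable fibres.

**Lemma 2.2.** *Let $f:C\to\mathbf P$ be a morphism of degree $\gamma:=\deg f^*\mathcal O(1)>0$ from a smooth projective curve. Then*
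$$\frac{v(f)}{\gamma}\le d-\frac{d-\ell(X)}{r}.$$

*Proof.* By Lemma 2.1 we must show that $\rho(f)/\gamma\ge(d-\ell(X))/r$. This ratio does not change when $C$ is replaced by a finite cover.

The bundle $\mathcal B:=(V\otimes\mathcal O_C)/f^*\mathcal O(-1)$ has rank $r$ and degree $\gamma$. Fix a rational number $0<\theta<1/r$. The twist of $\mathcal B^*$ by $\theta H$ has negative degree, so it is not nef. After a finite cover we may thus assume that $\mathcal B$ has a line subbundle $\mathcal T$ with $\deg\mathcal T>\theta\gamma$. For $c\in C$, let $L_c$ be the line through $f(c)$ in the direction $\mathcal T_c$.

Choose a birational modification $Y\to X\times C$ on which the line $\langle x,f(c)\rangle$ and the plane $\langle x,L_c\rangle$ define subbundles $\mathcal S_2\subset\mathcal S_3\subset V\otimes\mathcal O_Y$. Let $Q_2$ and $Q_3$ be the quotient bundles. The join $J$ is birational to $\mathbf P(\mathcal S_2)$, compatibly with the maps to $\mathbf P$, so $\rho(f)=c_{n+1}(Q_2)$.

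The natural map $\mathcal T\to\mathcal S_3/\mathcal S_2$ is not zero, since $X$ is not a line. Hence $\mathcal S_3/\mathcal S_2=\mathcal T(Z)$ with $Z$ effective. By (c),
$$\rho(f)=c_{n+1}(Q_3)+\bigl(c_1(\mathcal T)+Z\bigr)\cdot c_n(Q_3)\ \ge\ \deg\mathcal T\cdot\bigl(c_n(Q_3)\cdot Y_c\bigr),$$
where $Y_c$ is a general fibre of $Y\to C$.

The fibre $Y_c$ is birational to $X$. On it, $\mathcal S_3$ is an extension of $\mathcal O(-H')$ by a trivial bundle, where $H'$ is the hyperplane class of the projection from $L:=L_c$. Thus $c_n(Q_3)\cdot Y_c=H'^{\,n}$. There are two cases.

- If $L\not\subset X$, the scheme $X\cap L$ is curvilinear, hence a local complete intersection in $X$. So $H'^{\,n}=d-\operatorname{length}(X\cap L)$.
- If $L\subset X$, blowing up $L$ gives $H'^{\,n}=d-n+\deg N_{L/X}=d-1-A\cdot L$.

In both cases $H'^{\,n}=d-\ell(L)$. Therefore $\rho(f)\ge\theta\gamma\,(d-\ell(X))$, and we let $\theta$ tend to $1/r$. $\square$

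Let $\widetilde{\mathbf P}\to\mathbf P$ be the blow-up of $X$, with exceptional divisor $E$.

**Proposition 2.3.** *For every integer $s>d-(d-\ell(X))/r$, the class $sH-E$ is ample on $\widetilde{\mathbf P}$ and the class $sH-A$ is ample on $X$.*

*Proof.* Put $\sigma:=d-(d-\ell(X))/r$. For a curve $f$ in $X$ we have $v(f)=\gamma+\deg f^*A$, so $\sigma H-A$ is nef by Lemma 2.2.

Next take a curve in $\widetilde{\mathbf P}$, and let $f$ be the induced map from its normalization to $\mathbf P$. If $f$ is constant, $E$ has negative degree on the curve. If the curve is not in $E$, this degree is $v(f)$. In the remaining case $\mathcal O(E-H)$ pulls back to a subbundle of $f^*\mathcal N$ with globally generated quotient, so the degree of $E$ is at most $\gamma+\deg f^*A=v(f)$. Hence $\sigma H-E$ is nef.

Both classes become ample when $\sigma$ is replaced by a large number, hence for every $s>\sigma$. $\square$

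## 3. Pull-backs of the ideal sheaf

Let $\mu:W\to\mathbf P$ be admissible, and let $U\subset V$ be a subspace of dimension $e-1$. Consider the map
$$u:U\otimes\mathcal O_\Sigma\longrightarrow Q.$$
Let $\mathfrak q\subset\mathcal O_W$ be the ideal of the subscheme of $\Sigma$ defined by the maximal minors of $u$. The formation of $Q$ and $\mathfrak q$ commutes with dominant pull-back. For $W$ smooth and $U$ general, (c) shows that $V(\mathfrak q)$ is empty or of pure codimension two in $W$.

Let $G$ be an effective Cartier divisor. We call two sheaves *$G$-isogenous* if there is a homomorphism $\alpha:\mathcal F_1\to\mathcal F_2$, from one to the other, whose kernel and cokernel are killed by $\mathcal O(-G)$. There are then natural maps $\mathcal F_2(-2G)\to(\operatorname{im}\alpha)(-G)\to\mathcal F_1$. So, in whichever order the sheaves are named $\mathcal F$ and $\mathcal F'$, we have maps
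$$\mathcal F(-4G)\longrightarrow\mathcal F'(-2G)\longrightarrow\mathcal F \tag{1}$$
whose composite is multiplication by the equation of $4G$.

A *basic sheaf* will be a direct sum of copies of one of the following, with $1\le i\le e$:

- $\mathcal O(-D)$ or $\mathcal O_D(-i)$, if $\mu$ is of the first kind;
- $\mathcal O(-i)$ or $\mathcal O(-A)(-i)$, if $\mu$ is of the second kind.

**Lemma 3.1.** *Assume that $\mathfrak q=\mathcal O(-G)$ is invertible. Then $L\mu^*\mathcal I$ is a successive extension of at most $2e$ complexes $\mathcal F[m]$ with $m\ge0$. Each $\mathcal F$ is a vector bundle on $W$ or on $D$, and is $G$-isogenous to a basic sheaf.*

*Proof.* Locally $L\mu^*\mathcal O_X$ is the Koszul complex on the pull-backs of $e$ equations of $X$. Recall also that for a map $u$ of bundles of the same rank, the kernel and cokernel of each $\Lambda^iu$ are killed by $\det u$.

*First kind.* After a local change of basis, one equation pulls back to an equation of $D$ and the others pull back to zero. The homology of $L\mu^*\mathcal O_X$ in degree $i$ is therefore $\Lambda^i(Q^*(-1))$. So $L\mu^*\mathcal I$ is a successive extension of $\mathcal O(-D)$ and of the complexes $(\Lambda^iQ^*)(-i)[i-1]$, for $1\le i\le e-1$. The ideal of $\det u$ in $\mathcal O_D$ is the image of $\mathcal O(-G)$. Hence $\Lambda^iQ^*\to\Lambda^iU^*\otimes\mathcal O_D$ is a $G$-isogeny.

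*Second kind.* All the equations pull back to zero. The homology of $L\mu^*\mathcal I$ is $(\Lambda^iQ^*)(-i)$ in degree $i-1$, for $1\le i\le e$. Locally one maximal minor of $u$ divides the others. By Cramer's rule, $u$ factors through a subbundle $Q'\subset Q$ of rank $e-1$, and the determinant of $U\to Q'$ has divisor $G$. There are exact sequences
$$0\longrightarrow\Lambda^{e-i}Q'\otimes\mathcal O(-A)\longrightarrow\Lambda^iQ^*\longrightarrow\Lambda^iQ'^*\longrightarrow0 .$$
The maps $\Lambda^{e-i}U\otimes\mathcal O\to\Lambda^{e-i}Q'$ and $\Lambda^iQ'^*\to\Lambda^iU^*\otimes\mathcal O$ are $G$-isogenies. $\square$

The next lemma says that $G$ is small, uniformly in $W$.

**Lemma 3.2.** *Let $W$ be smooth of dimension $w\ge2$, let $\mu$ be admissible and generically finite onto its image, and let $U$ be general. Let $Z\to W$ be the normalized blow-up of $\mathfrak q$, with $\mathfrak q\mathcal O_Z=\mathcal O(-G)$. Put $T:=w\delta$. Then for some $m\ge1$ there is a nonzero section of $\mathcal O_Z(mT)$ vanishing on $mG$.*

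*Proof.* We have $h^0(W,mTH)=m^wT^wH^w/w!+O(m^{w-1})$ with $H^w>0$. We show that the required vanishing is ensured by at most
$$\frac{m^w\,T^{w-2}}{2\,(w-2)!}\;v(\mu)+O(m^{w-1}) \tag{2}$$
linear conditions on these sections. This suffices, because $v(\mu)\le d\cdot H^w$ by Lemma 2.1 and $T^2>w(w-1)d/2$. Put $Y:=V(\mathfrak q)$, which we may assume nonempty.

*First kind.* Here $Y$ is the zero scheme of $\det u$ on $D$. It is a local complete intersection, and its conormal bundle is an extension of $\det Q^{-1}$ by $\mathcal O(-D)$. Belonging to $\mathfrak q^m$ therefore imposes at most
$$\sum_{a+b<m}h^0\bigl(Y,\;mTH-aD-b\,c_1(Q)\bigr) \tag{3}$$
conditions.

Let $\zeta$ be the hyperplane class of $\mathbf P(U)$, and let $Y^\sharp\subset D\times\mathbf P(U)$ be the zero scheme of the map $\mathcal O(-\zeta)\to Q$. By (c), $Y^\sharp$ has pure dimension $w-2$, and $Y^\sharp\to Y$ is an isomorphism between dense open subschemes.

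On $Y^\sharp$ the map $\mathcal O(-\zeta)\to\mu^*\mathcal N$ takes values in $\mathcal O(D-H)$. It vanishes on no component, since its zero locus in $D\times\mathbf P(U)$ has dimension at most $w-3$. So $D-H+\zeta$ is effective on each reduced component of $Y^\sharp$. As $H$, $\zeta$ and $c_1(Q)$ are globally generated, the class
$$m(TH+\zeta)-\bigl(mTH-aD-b\,c_1(Q)\bigr)$$
is effective on each reduced component as well.

Now filter $\mathcal O_Y$ by twists of structure sheaves of subvarieties, and apply (a) to the nef class $TH+\zeta$. Uniformly in $a$ and $b$, each term of (3) is at most
$$\frac{m^{w-2}}{(w-2)!}\,(TH+\zeta)^{w-2}\cdot[Y^\sharp]+O(m^{w-3}).$$
Since $[Y^\sharp]=c_{e-1}(Q\otimes\mathcal O(\zeta))$, the class $\zeta^i\cdot[Y^\sharp]$ pushes forward to $c_{i+1}(Q)\cdot[D]$. Using $T\ge w$, we get
$$(TH+\zeta)^{w-2}\cdot[Y^\sharp]=\sum_i\binom{w-2}{i}T^{w-2-i}\,c_{i+1}(Q)\cdot H^{w-2-i}\cdot[D]\ \le\ T^{w-2}v(\mu).$$
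There are $m(m+1)/2$ terms in (3), which gives (2).

*Second kind.* Here $[Y]=c_2(Q)$. The locus where $u$ has a kernel of dimension $j$ has codimension at least $j(j+1)$. The blow-up of $\mathfrak q$ lies in the variety of covectors of $Q$ that kill $U$, so its fibres over this locus have dimension at most $j$. It follows that every component of $G$ dominates a component of $Y$. It is thus enough that our section lie in $\mathfrak q^m$ at the generic points of $Y$.

Complete $U$ to a general flag $U_0\subset U\subset U_1$ in $V$, with $\dim U_0=e-2$ and $\dim U_1=e+1$. Let $W^\circ$ be the open set where $U_0\to Q$ is injective and $U_1\to Q$ is surjective. It contains the generic points of $Y$. The kernel of $U_1/U_0\to Q/U_0$ defines a morphism
$$\psi:W^\circ\longrightarrow\mathbf P(U_1/U_0)=\mathbf P^2 .$$
Its scheme-theoretic fibre over the general point $o:=[U/U_0]$ is $Y\cap W^\circ$.

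Let $\widehat W$ be the closure of the graph of $\psi$ in $W\times\mathbf P^2$. As $o$ is general, $\widehat W$ is flat over a neighbourhood of $o$, and all the generic points of the fibre $\Phi$ over $o$ lie in $W^\circ$. By flatness, belonging to $\mathfrak m_o^m\mathcal O_{\widehat W}$ imposes at most $\binom{m+1}{2}h^0(\Phi,mTH)$ conditions. Since $H^{w-2}\cdot[\Phi]=c_2(Q)\cdot H^{w-2}\le v(\mu)$, we obtain (2) again. $\square$

## 4. Frobenius powers and the proof of the main theorem

Fix an integer $s$ such that $sH-E$ is ample on $\widetilde{\mathbf P}$ and $sH-A$ is ample on $X$. Define
$$\kappa_0=\kappa_1:=s+e,\qquad \kappa_w:=\kappa_{w-1}+8ew\delta\quad(w\ge2).$$

Assume first that $k$ has characteristic $p>0$. The letter $q$ denotes a power of $p$, and $F_q$ is the corresponding power of the absolute Frobenius. Testing vanishing on Frobenius pull-backs follows Arapura [A]. Cutting down by sections obtained from a dimension count is familiar from [AS].

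We say that a coherent sheaf $\mathcal G$ on $\mathbf P$ has property $(V_\kappa)$ if, for every real $\kappa'>\kappa$ and all $q\gg0$,
$$H^i\bigl(\mathbf P,\;F_q^*\mathcal I\otimes^{L}\mathcal G(j)\bigr)=0\qquad\text{for all } i\ge1,\ j\ge q\kappa' .$$
This property passes to twists, extensions and direct summands.

**Proposition 4.1.** *Every coherent sheaf on $\mathbf P$ of dimension at most $w$ has property $(V_{\kappa_w})$.*

*Proof.* We use induction on $w$. By a prime filtration, it suffices to treat $\mathcal O_{W_0}$ for an integral subvariety $W_0$ of dimension $w$.

*Step 1: choice of a model.* By (b), choose an admissible morphism $W\to\mathbf P$, generically finite onto $W_0$, with $W$ smooth. If $W_0\not\subset X$, we take an alteration of its strict transform in $\widetilde{\mathbf P}$. Choose $U$ general, let $Z\to W$ be the normalized blow-up of $\mathfrak q$, and let $\mu:Z\to\mathbf P$ be the composite. Write $\mathfrak q\mathcal O_Z=\mathcal O(-G)$.

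Let $\mathcal M$ be a line bundle on $Z$, so ample that it has no higher direct images on $\mathbf P$ and, in the first kind, none on $\widetilde{\mathbf P}$. The sheaf $\mathcal G:=\mu_*\mathcal M$ is torsion-free of positive rank on $W_0$. It embeds in a sum of copies of some $\mathcal O_{W_0}(t)$, with cokernel of dimension less than $w$. So it suffices to prove $(V_{\kappa_w})$ for $\mathcal G$.

For a perfect complex $\mathcal F$ on $Z$, put
$$\mathbb H^i_q(\mathcal F,j):=H^i\bigl(Z,\;LF_q^*\mathcal F\otimes\mathcal M(j)\bigr).$$
By the projection formula, the groups we must show to vanish are the $\mathbb H^i_q(L\mu^*\mathcal I,j)$.

*Step 2: basic sheaves.* If $\mathcal F'$ is basic, then for $q\gg0$,
$$\mathbb H_q^i(\mathcal F',j)=0\qquad\text{for all } i\ge1,\ j\ge q(s+e). \tag{4}$$
Indeed, for $0\le a\le e$ each of the classes
$$(j-qa)H,\qquad (j-qa)H-qE,\qquad (j-qa)H-qA$$
is the sum of a nef class and $q$ times a fixed ample class, on $\mathbf P$, $\widetilde{\mathbf P}$ and $X$ respectively. Apply (a) to the direct image of $\mathcal M$ on the relevant variety. For $\mathcal O_D$, use in addition that $LF_q^*\mathcal O_D$ is the cone of $\mathcal O(-qD)\to\mathcal O$.

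If $w\le1$, then $G=0$, and Lemma 3.1 together with (4) completes the proof. From now on $w\ge2$.

*Step 3: a multiplication map vanishes.* Let $g\in H^0(Z,\mathcal O(mT))$ be given by Lemma 3.2, with $T=w\delta$. Put
$$b:=\lceil 2q/m\rceil,\qquad h:=g^{b},\qquad \tau:=bmT\le(2q+m)T .$$
Then $h$ is a section of $\mathcal O(\tau)$ that vanishes on $2qG$.

Let $\mathcal F$ be one of the sheaves in Lemma 3.1, and let $\mathcal F'$ be a basic sheaf $G$-isogenous to it. Apply $LF_q^*$ to (1). This shows that multiplication by $h^2$ factors as
$$(LF_q^*\mathcal F)(-2\tau)\longrightarrow(LF_q^*\mathcal F')(-\tau)\longrightarrow LF_q^*\mathcal F .$$
By (4), the map $h^2:\mathbb H^i_q(\mathcal F,j-2\tau)\to\mathbb H^i_q(\mathcal F,j)$ is zero for $i\ge1$ and $j-\tau\ge q(s+e)$.

The complex $L\mu^*\mathcal I$ is a successive extension of at most $2e$ such sheaves, each shifted into a degree $\le0$. Going through the corresponding long exact sequences, we find that
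$$h^{4e}:\mathbb H^i_q(L\mu^*\mathcal I,\,j-4e\tau)\longrightarrow\mathbb H^i_q(L\mu^*\mathcal I,\,j) \tag{5}$$
is zero for $i\ge1$ and $j-4e\tau\ge q(s+e)$.

*Step 4: induction.* The section $g$ defines an injection $\mathcal G(-mT)\to\mathcal G$. Its cokernel $\mathcal G'$ has dimension less than $w$ and does not depend on $q$. The cokernel of
$$h^{4e}=g^{4eb}:\mathcal G(j-4e\tau)\longrightarrow\mathcal G(j)$$
is a successive extension of sheaves $\mathcal G'(j')$ with $j'\ge j-4e\tau$.

Let $\kappa'>\kappa_w=\kappa_{w-1}+8eT$, and choose $\kappa''$ with $\kappa_{w-1}<\kappa''<\kappa'-8eT$. For $q\gg0$ and $j\ge q\kappa'$ we have
$$j-4e\tau\ \ge\ q\kappa''\ \ge\ q(s+e).$$
Since $\mathcal G'$ has property $(V_{\kappa_{w-1}})$, the map (5) is surjective for $i\ge1$. By Step 3 it is also zero. Hence its target vanishes. $\square$

**Theorem 4.2.** *Let $k$ have any characteristic. If $s$ is an integer such that $sH-E$ and $sH-A$ are ample, then*
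$$\operatorname{reg}X\le s-1+4r^3\delta .$$

*Proof.* Suppose first that the characteristic is $p>0$. Let $i\ge1$ and $j>\kappa_r$. Proposition 4.1 for $\mathcal O_{\mathbf P}$ gives $H^i((F_q^*\mathcal I)(qj))=0$ for $q\gg0$. As $\mathcal O_{\mathbf P}$ is a direct summand of $F_{q*}\mathcal O_{\mathbf P}$, the projection formula gives $H^i(\mathcal I(j))=0$.

For $i>n+1$ the groups $H^i(\mathcal I(j))$ agree with $H^i(\mathcal O_{\mathbf P}(j))$. Hence $\mathcal I$ is $(\kappa_r+n+2)$-regular. Since $e\le r-1$,
$$\kappa_r+n+2=s+r+2+4e(r^2+r-2)\delta\ \le\ s-1+4r^3\delta .$$

In characteristic zero, spread $X$ out over a finitely generated $\mathbf Z$-algebra. After shrinking the base, the geometric fibres are smooth and irreducible of degree $d$, and the two classes are ample on them. The bound holds at the closed points. By semicontinuity it holds at the generic point. $\square$

*Proof of Theorem 1.2.* Let $s$ be the least integer greater than $d-(d-\ell(X))/r$. Apply Proposition 2.3 and Theorem 4.2. $\square$

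## 5. Examples and remarks

**Remark 5.1.** Lines do force large regularity. The sheaf $\mathcal I(\operatorname{reg}X)$ is globally generated. Restricting it to a line $L$ gives
$$\operatorname{reg}X\ge\ell(L)\ \text{ if }L\not\subset X,\qquad \operatorname{reg}X\ge1+\frac{\ell(L)-1}{e}\ \text{ if }L\subset X.$$
So when $\ell(X)$ is attained by a line not contained in $X$,
$$\frac{d-\ell(X)}{r}-4r^3\delta\ \le\ d-\operatorname{reg}X\ \le\ d-\ell(X).$$

The least real $s$ for which $sH-E$ is nef is the $s$-invariant of [CEL]. In characteristic zero, the method of [BEL] bounds the regularity by about $e$ times this invariant. Theorem 4.2 removes the factor $e$, at the price of the condition on $A$ and of a term in $\sqrt d$. That term is necessary.

**Example 5.2.** Let $k=\mathbf C$, and let $X_1\subset\mathbf P^3$ be a smooth rational quartic. It is cut out by cubics, its normal bundle has degree $14$, and its Hartshorne-Rao module is $k$, placed in degree $1$.

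Let $X_m$ be the inverse image of $X_1$ under the map $\mathbf P^3\to\mathbf P^3$ given by four general forms of degree $m$. This is a smooth curve of degree $d=4m^2$. By flatness, its Hartshorne-Rao module is the quotient of the polynomial ring by the four forms, shifted so as to start in degree $m$. Hence $X_m$ is connected. The module ends in degree $5m-4$, so $\operatorname{reg}X_m\ge5m-2$.

On the other hand, $X_m$ is cut out by forms of degree $3m$, and $A\equiv(7m/2-2)H$. So $s=\lceil7m/2\rceil$ satisfies the hypothesis of Theorem 4.2, while
$$\operatorname{reg}X_m-s\ \ge\ \tfrac34\sqrt d-3 .\qquad\square$$

**Remark 5.3.** Smoothness cannot be dropped from Corollary 1.4. In every sufficiently large fixed dimension, Choe [Ch] constructs singular varieties whose regularity grows faster than linearly in the degree.

**Remark 5.4.** Corollary 1.3 says nothing when $d$ is small compared with $r$. For large $d$ it leaves open the varieties with $\ell(X)>d-5r^4\delta$, for which we only obtain $\operatorname{reg}X\le d+4r^3\delta$. They include the varieties with a $(d-e+1)$-secant line, where the conjectured bound would be an equality. The induction of Section 4 loses a twist of order $\sqrt d$ before it reaches such a line, so a further argument is needed there.
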